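# Global regularity for the supercritical Córdoba–Córdoba–Fontelos equation near the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant σ₀ < 1 such that the Córdoba–Córdoba–Fontelos equation with dissipation Λ^σ, σ₀ ≤ σ < 1, has a global smooth solution for every smooth datum. The reason is an a priori Hölder estimate that is produced by the nonlinearity and is uniform in the viscosity.

## 1. Introduction

We study
$$\Theta_t+(H\Theta)\Theta_x+\nu_0\Lambda^\sigma\Theta=0\tag{1}$$
on ℝ or 𝕋, where $Hg(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(y)}{x-y}dy$ and $\Lambda=H\partial_x$. The function $-\Theta_x$ solves the generalized Constantin–Lax–Majda equation with $a=-1$. The maximum principle makes $\sigma=1$ critical.

The following results were known.

- Smooth solutions can blow up if $\nu_0=0$ [3, 4], or if $\sigma<1/2$ [12, 9, 14].
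- They are global if $\sigma\ge1$ [3, 7].
- Below the critical exponent, large-data global regularity was known for logarithmically supercritical dissipation [6], and for $\sigma$ close to 1 *depending on the size of the datum* [8].

The range $1/2\le\sigma<1$ is Open Problem 1 of Kiselev [9], restated recently in [13, 16]. Silvestre and Vicol [14] conjectured an a priori $C^{1/2}$ bound, and hence global regularity. On the other hand, numerical self-similar profiles indicate blowup up to $\sigma\approx0.68$ [15]. For the Burgers equation, blowup occurs for every $\sigma<1$ [10].

**Theorem 1.** *There is an absolute constant $\sigma_0<1$ with the following property. For every $\sigma\in[\sigma_0,1]$, $\nu_0>0$ and $\Theta_0\in H^\infty(\mathbb R)$ or $H^\infty(\mathbb T)$, equation (1) has a global smooth solution.*

**Theorem 2.** *There are absolute constants $\alpha,C>0$ such that, for $\sigma\in[\sigma_0,1]$ and every $\nu_0\ge0$, each $H^\infty$ solution satisfies, as long as it exists,*
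$$|\Theta(x,t)-\Theta(y,t)|\le C(\operatorname{osc}\Theta_0)^{1-\alpha}\,(|x-y|/t)^\alpha .$$

No size, sign or symmetry condition is imposed. We do not compute $\alpha$ or $\sigma_0$, and we make no claim for $1/2\le\sigma<\sigma_0$.

**Idea of the proof.** Suppose a point where $\Theta$ is almost maximal lies next to a deep well. We follow this point backward in time, jumping to higher points when they appear. At an exact maximum, the integral inequality of [3, 4] would make a weighted depth of the well blow up backward in time, which is impossible for a smooth solution.

At an approximate maximum there is an error at every scale. It is harmless except where the solution resembles the stationary cusp $-\sqrt{\max(-x,0)}$. This obstruction is real: the collapsing semicircle (the time reversal of a weak solution recalled in [14]) has such cusps and violates every Hölder estimate.

We show that the errors are summable along any chain of cusp-like scales. This uses finite speed of propagation on the flat side of the cusp. The resulting estimate gives finite speed of propagation back with a better constant. Smoothness starts this bootstrap.

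The $L^1$ dissipation identity and its use in De Giorgi's method come from [14]. The moving cylinders of §4 come from [1], and the maximum principles of §4 from [11, 2].

**Conventions.** We fix an $H^\infty$ solution $\Theta$ on a compact time interval, with $7/8\le\sigma\le1$. Periodic functions are viewed on ℝ. We write $g^\pm$ for positive and negative parts, and $g_R=\varphi_R*g$ for a fixed even mollifier $\varphi$ supported in $[-1,1]$.

We fix small absolute constants $\gamma\ll\vartheta\ll1$ and $\varepsilon\ll\varepsilon_1\ll1$. The main small parameter is $\kappa$, and
$$\eta=\kappa^{1/1000},\qquad\lambda=\kappa^{1/100}.$$
The symbol $o(1)$ tends to zero with $\kappa$, uniformly in the solution, for fixed kernels, cutoffs and integer $N$.

## 2. Frames and finite speed of propagation

For $g\in L^1$, smooth near the support of a cutoff $\zeta$, and $p=g^-$,
$$\begin{aligned}-\int\zeta^2g_xHg&=\|\zeta g\|_{\dot H^{1/2}}^2+O(\|\zeta\|_{C^2}^2\|g\|_1^2),\\ -\int\zeta^2p_xHg&\le-\|\zeta p\|_{\dot H^{1/2}}^2+C\|\zeta\|_{C^2}^2\|p\|_{L^1(\operatorname{supp}\zeta)}\|g\|_1 .\end{aligned}\tag{2}$$
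To see this, integrate by parts and symmetrize. The error kernels are bounded difference quotients of $\zeta$ and $\zeta\zeta'$. The kernel coupling $g^-(x)$ to $g^+(y)$ is a positive multiple of $-\zeta^2/(x-y)^2+2\zeta\zeta'/(x-y)\le\zeta'^2$.

A *frame* with amplitude unit $\Omega>0$, centre $\Xi$, radius $R$ and level $M$ is given by
$$\Xi'=(H\Theta)_R(\Xi),\qquad R'=R(\Lambda\Theta)_R(\Xi),\qquad M'=-\nu_0(\Lambda^\sigma\Theta)_R(\Xi).$$
Put $\theta(x,t)=\Omega^{-1}[\Theta(\Xi+Rx,t')-M]$ with $dt=\Omega\,dt'/R$. Then
$$\theta_t+u\theta_x+\nu\Lambda^\sigma\theta=c(t),\qquad\nu=\nu_0R^{1-\sigma}/\Omega .$$
Here $u-H\theta$ is affine, $\int\varphi u=\int\varphi u_x=0$, and $c=\nu\int\varphi\Lambda^\sigma\theta$. Let
$$n(t)=\int|\theta|(1+|x|)^{-5/2}dx,\qquad v=1+n,\qquad\bar\nu=\sup\nu .$$
On $[-7,7]$, the velocity and force not generated by $\theta1_{[-8,8]}$ are smooth, of sizes $O(n)$ and $O(\nu n)$.

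A frame on $I=[t_0,t_1]$ is *small* if $|I|\le1$, $\sup R\le\kappa^{-1}\inf R$, and
$$\theta\le\eta\ \text{ on }[-8,8]\times I,\qquad n(t_0)+\|n\|_{L^2(I)}\le\eta .$$
If also $\bar\nu\le1$, then (2) gives
$$\sup_I\|\theta\|_{L^1(-6,6)}+\int_I\|\theta\|^2_{H^{1/2}(-6,6)}dt\le C\eta.\tag{3}$$

**Property FS(κ).** *In every small frame, $\theta(0,t_1)\le\max_{|x|\le1}\theta(x,t_0)+\kappa^{-500}\bar\nu$.*

To prove it, one may assume $\bar\nu\le\kappa^{500}$ and $\theta(0,t_1)\ge-C\eta$, since otherwise it is trivial.

**Lemma 3.** *FS(κ) holds for all sufficiently small κ, depending on $\Theta$.*

*Proof.* The integral $\int_I\|\theta_x\|_\infty dt$ is bounded independently of the frame. On $[-2,2]$ we have $|u|\le C(n\|\theta_x\|_\infty)^{1/2}+Cn$. Hence $\rho(t)=\int_t^{t_1}\|u\|_{L^\infty(-2,2)}\le1/4$ for small κ.

Let $\Upsilon$ be a smooth nondecreasing function equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. The maximum over $[-1,1]$ of $\theta-C\eta\Upsilon(4(|x|-\rho))$ is interior. Backward in time it decreases at rate at most $C\nu v$. ∎

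## 3. The backward path and the main estimate

Fix a small frame and $w\le\kappa^{100}$, with $\bar\nu\le w^4$ and $\theta(0,t_1)\ge-1/2$. Let $\zeta_0$ be a cutoff equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $k(\tau)=(1+(e^\tau/w)^\gamma)^{-1}$.

A *state* consists of a centre $Z$, a level $m$ and a scale $0<\ell\le w$. Put $h(s)=m-\theta(Z+s)$, $\langle s\rangle=(s^2+\ell^2)^{1/2}$, and
$$b(\tau)=\kappa^{-1}e^{\tau/4}+\tfrac18\int e^{-|\tau-\log\langle s\rangle|/4}\zeta_0^2h^+\langle s\rangle^{-3/2}ds,\qquad B(d)=\sqrt d\,b(\log d),\qquad B=B(\ell),$$
$$A=\ell\int\frac{\zeta_0^2h^+}{\langle s\rangle^2}ds,\qquad\mathcal J=\int\frac{\zeta_0^2h^+k(\log\langle s\rangle)}{\langle s\rangle}ds+\varepsilon_1B,\qquad\mathcal D=\int_{-\infty}^0|k'|b^2d\tau .$$
Note that $|b'|\le b/4$. The force $F=c+\nu\Lambda^\sigma(h1_{|s|>e})$ is $O(\nu v)$ in $C^1(-2,2)$.

The path starts at $(0,t_1)$ and runs backward in *steps*. A step starting at a point $X$ takes $Z=X$, $m=\theta(X)$, and an $\ell$ that maximizes $\mathcal J$. Let $B_0$ be the initial value of $B$. During the step $\ell$ is fixed and
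$$\dot Z=u_\ell(Z),\qquad\dot m=F(0)-\kappa\nu\ell^{-\sigma}B_0+C_1\nu\big(\ell v+\ell^{-\sigma}B_01_{\ell>w/2}\big).$$
Dots always denote forward time derivatives. The step ends as soon as one of the following occurs.

- **(a)** $B\notin(B_0/2,2B_0)$.
- **(b)** The integral of $B_0+\ell v$ over the step reaches $\varepsilon\ell$.
- **(c)** For some $|s|\le1$, $-h(s)\ge\kappa B(d)$, where $d=\max(|s|,\ell)$.
- **(d)** For some $|s|\le C_2\varepsilon\ell$ with $h(s)\le0$, changing the scale of the state $(Z+s,\theta(Z+s),\ell)$ can increase $\mathcal J$ by $\sqrt\varepsilon B_0$.

In cases (c) and (d) we restart from $Z+s$. In cases (a) and (b) we restart from the point $X$ of the next lemma. We set $d=\ell$ except in case (c). The path is stopped at $t_0$, or when $|Z|>1$.

**Lemma 4.** *Throughout a step there is a point $X$ with $|X-Z|\le C_2\varepsilon\ell$ and $\theta(X)\ge m$. Moreover $A\le C\varepsilon_1^{1/6}B$.*

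*Proof.* Suppose $X$ exists at a given time. Since (c) and (d) fail and $|(\ell\partial_\ell)^2\mathcal J|\le CB$, we have $\ell\partial_\ell\mathcal J\ge-C\varepsilon^{1/4}B$. If $\ell\le w/2$, we also have $\ell\partial_\ell\mathcal J\le C\varepsilon^{1/4}B$. Now
$$\ell\partial_\ell\mathcal J=\tfrac34\varepsilon_1B-A',\qquad A'\asymp\ell^2\int\zeta_0^2h^+k\,\langle s\rangle^{-3}ds .$$
By Hölder's inequality, $cA'\le A\le CA'^{1/6}B^{5/6}$. This gives the bound on $A$, and also $A\ge c\varepsilon_1B$ when $\ell\le w/2$.

To propagate $X$, let $\phi=3\kappa B_0\Upsilon((|s|-\rho)/\varepsilon\ell)$, where $\rho$ is a large multiple of the integral in (b). Consider a nonnegative maximum of $-h-\phi$ on $|s|\le\ell$. Since (c) fails, it is attained within $C_2\varepsilon\ell$ of the centre. Call that point $X$.

Failure of (d), with the new scale tending to zero, gives $\int_{|y|<\ell}(\theta(X)-\theta(X+y))^+dy/|y|\le CB$. The opposite part is controlled by $\phi$. Hence $|u(X)-\dot Z|\le C(B_0+\ell v)\le|\dot\rho|$, so the transport term is favourable. At $X$ we also have
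$$-\Lambda^\sigma(h1_{|s|\le e})\ge\ell^{-\sigma}(cA-C\kappa\varepsilon^{-1}B).$$
By the choice of $\dot m$, the maximum is nondecreasing backward in time. It is initially nonnegative. ∎

There are finitely many steps. Indeed, smoothness bounds $\ell$ below, bounds $\mathcal J$ above, and makes $\mathcal J$ and $B$ Lipschitz during steps. So (a) and (b) take a definite time, (c) raises $m$ by a definite amount, and (d) raises $\mathcal J$ by at least $(\sqrt\varepsilon-C\varepsilon)B_0$.

The *gain* $\mathfrak g$ is the positive measure with density $\kappa\nu\ell^{-\sigma}B_0$ and with atoms equal to the jumps of $m$. Thus
$$|m(t)-\theta(0,t_1)-\mathfrak g([t,t_1])|\le\bar\nu w^{-3}.\tag{4}$$
When convenient we regard a jump of $m$ as a continuous motion taking no time.

**Proposition 5 (main estimate).** *There is an absolute $\kappa_0$ such that, if $\kappa\le\kappa_0$ and FS(κ/2) holds, then at every stage $t$ of the path*
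$$\mathcal J(t_1)+\int_t^{t_1}\mathcal D+\sum_{\rm steps}B_0\le\kappa^{-3}\big(\mathcal J(t)+\mathfrak g([t,t_1])+w^\gamma\big).$$

It is proved in §§5–9.

## 4. The main estimate implies the theorems

### 4.1 Closing the bootstrap

We show that Proposition 5 implies FS(κ). Take $w=\kappa^{100}$. By Lemma 4 and (4), it suffices to prove $|Z|\le1/2$.

Split $\mathcal J$ at $\langle s\rangle=w'\le1$. Then (3) and the Cauchy–Schwarz inequality give
$$\mathcal J\le C/w'+C(w^\gamma w'^{1-\gamma}\mathcal D)^{1/2},\qquad\mathcal J^2\le Cw^\gamma\mathcal D.\tag{5}$$
So $\mathcal D\ge c\mathcal J^{5/2}$ when $\mathcal J$ is large. Also $\ell\le C\min(w,1/\mathcal J)$ and $B\ge c\ell^{3/4}(1+\mathcal J)$. Therefore
$$\sqrt{\mathcal D}\le C+C\mathcal D(1+\mathcal J)^{-5/4},\qquad\ell\le Cw^{1/8}B(1+\mathcal J)^{-9/8}.$$
By Proposition 5, $\mathcal I=1+\int_t^{t_1}\mathcal D+\sum B_0$ is at most $C\kappa^{-3}(1+\mathcal J)$. Integrating against $d\mathcal I$ gives
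$$\int\sqrt{\mathcal D}\,dt\le C\kappa^{-4},\qquad\sum_{\rm steps}\ell\le Cw^{1/8}\kappa^{-4}.$$

A jump of $Z$ longer than $\ell$ is at most the jump of $m$, so such jumps total at most $C\eta$. During a step, failure of (c) gives $|u_\ell-u_w|(Z)\le C(B(w)+wv)$, and $B(w)^2\le Cw\mathcal D$. Finally, (3) gives $\int|u_w(Z)|dt\le C(\eta\log(1/w))^{1/2}$. The total displacement is $o(1)$, which proves FS(κ).

By Lemma 3 and induction, **FS(κ) holds for all $\kappa\le\kappa_0$**. For the rest of §4 we take $\kappa=\kappa_0$.

Suppose a frame has $|I|=1$ and is small with a much smaller $\eta'$ in place of $\eta$. Take $w=\eta'^{2/\gamma}$ and assume $\bar\nu\le w^4$, $\theta(0,t_1)\ge-\eta'$. The same displacement bounds hold, so the path reaches $t_0$.

If $\mathcal J(t_1)\gg\mathfrak g(I)+w^\gamma$, then Proposition 5 and (5) give $-\dot Y\ge cw^{-\gamma}Y^2$ for $Y=\mathcal J(t_1)+\int_t^{t_1}\mathcal D$. Then $Y$ blows up before $t_0$ is reached, which is impossible. Hence
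$$\frac1w\int_{-w}^w(\theta(0,t_1)-\theta(s,t_1))^+ds\le C\Big(\sup_{[-8,8]\times I}\theta-\theta(0,t_1)+w^\gamma+\bar\nu w^{-3}\Big).\tag{6}$$

### 4.2 Decay of oscillation

**Lemma 6.** *There are absolute constants $\delta,\rho,\nu_1>0$ with the following property. Let $\theta$ be a rescaled solution in translating coordinates with $u_1(0)=0$ and $\nu\le\nu_1$. Suppose that for $-1\le t\le0$ we have $|\theta|\le10(1+|x|)^{1/2}$ on ℝ and $-1\le\theta\le0$ on $[-1,1]$. Then $\theta$ has oscillation at most $1-\delta$ on $Q=[-\sqrt\rho,\sqrt\rho]\times[-2\rho,0]$.*

*Proof.* Take $\eta'$ small, $w=\eta'^{2/\gamma}$, $r=\eta'^{1/2}w$ and $L=\log(1/r)$. Then take $\delta,\rho,\nu_1$ much smaller. Mollified velocities at scales in $[r,1]$ are $O(L)$.

We may assume $\theta\ge-\delta$ somewhere in $Q$. FS, with radius $r$ and unit $C/\eta$, gives a point with $t_2\asymp-r$, $|x_2|\le CLr$ and $\theta(x_2,t_2)\ge-\delta-C\nu$. Apply (6) there, with radius $1/100$ and unit $C/\eta'$. It gives $\|\theta(t_2)\|_{L^1(|x|<w/200)}\le C\eta'w$.

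For cutoffs at scale $w$, (2) gives $\frac d{dt}\int\zeta^2|\theta|\le CLw^{-1}\int_{\operatorname{supp}\zeta}|\theta|+C\nu$. Using this twice,
$$\sup_{t_2\le t\le0}\|\theta\|_{L^1(|x|<w/1000)}\le Cw\big(\eta'+(Lr/w)^2\big)\le CL^2\eta'^{1/2}r .$$

Rescale space and time by $r$. Let $p_i=(2^{-i-2}-\frac12-\theta)^+$. Let $\zeta_i$ be nested space-time cutoffs that shrink to $\{|x|\le1,\ t\ge t_2/2r\}$. Put $U_i=\sup_t\int\zeta_i^2p_i+\int\|\zeta_ip_i\|^2_{H^{1/2}}dt$. By (2), convexity, and the inequality $\int p^{5/2}\le\|p\|_1^{1/2}\|p\|_4^2$,
$$U_{i+1}\le C^{i+1}L\,|\{p_{i+1}>0\}\cap\operatorname{supp}\zeta_{i+1}|\le C^{i+1}LU_i^{3/2},\qquad U_0\le CL^3\eta'^{1/2}.$$
So $U_i\to0$, and $\theta\ge-1/2$ on $Q$. ∎

Define $\alpha_1$ by $\rho^{\alpha_1}=1-\delta$, decreasing $\delta$ so that $\delta,\alpha_1\le1/2$. Assume $1-\sigma\le\alpha_1$. Fix $(x,t)$ and put
$$\Omega=\operatorname{osc}\Theta_0,\qquad R_i=\rho^i\Omega t,\qquad\Omega_i=\max\big((1-\delta)^i\Omega,\ \nu_0R_i^{1-\sigma}/\nu_1\big).$$
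Let $Q_i$ be the cylinder of radius $R_i$ and duration $R_i/\Omega_i$ that ends at $(x,t)$ and follows $(H\Theta)_{R_i}$.

Inductively, $\operatorname{osc}_{Q_i}\Theta\le\Omega_i$. Indeed, the earlier cylinders supply the growth hypothesis of Lemma 6. The centre of $Q_{i+1}$ moves by $O(\rho\log(1/\rho))$ in the rescaled $Q_i$, so $Q_{i+1}\subset Q$. Therefore, with $d=|x-y|$,
$$|\Theta(x,t)-\Theta(y,t)|\le C\Omega(d/\Omega t)^{\alpha_1}+C\nu_0d^{1-\sigma}.\tag{7}$$

### 4.3 Proof of Theorem 2

Let $\alpha\le\alpha_1$ be small and $C_*$ large. Consider a first time at which $\Theta(x)-\Theta(y)=\omega:=C_*\Omega(d/\Omega t)^\alpha$ for some $x\ne y$. Then $d\le\Omega t$, so $1/t\le\omega/d$. Also (7) forces $\omega\le C\nu_0d^{1-\sigma}$. This is already impossible if $\nu_0=0$.

Put $g(s)=\omega-\Theta(x+s)+\Theta(y+s)\ge0$ and $D=\int g|s|^{-1-\sigma}ds$. Move the difference onto a smooth kernel at scale $Cd$ and use the Hölder bound. The average of $g$ at that scale is then at least $\omega/2$, and the far part of $H\Theta(x)-H\Theta(y)$ is $O(\omega)$. Hence
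$$\omega+|H\Theta(x)-H\Theta(y)|\le Cd^\sigma D.$$
The time derivative of $\Theta(x)-\Theta(y)-\omega$ is thus at most $(C\alpha\omega d^{\sigma-1}-c\nu_0)D$. This is negative for a small absolute $\alpha$, a contradiction. We set $\sigma_0=\max(7/8,1-\alpha/2)$. ∎

### 4.4 Proof of Theorem 1

Away from $t=0$, Theorem 2 gives $[\Theta]_{C^\alpha}\le M$. At a point where $|\Theta_x|$ attains its maximum $G$, put $r=(CM/G)^{1/(1-\alpha)}$ and $D=|\Lambda^\sigma\Theta_x|$. The same splitting, now at scale $r$, gives $G+|\Lambda\Theta|\le Cr^\sigma D$. So $\dot G\le(CGr^\sigma-\nu_0)D$. This is negative for large $G$, because $\sigma>1-\alpha$.

Thus $\Theta_x$ stays bounded. The standard estimate $\frac d{dt}\|\Theta\|_{H^m}\le C_m(\|\Theta_x\|_\infty+\|\Lambda\Theta\|_\infty)\|\Theta\|_{H^m}$ and the logarithmic Sobolev inequality continue the local solution [7] for all time. ∎

## 5. The basic inequality

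Let $\tau_*=\log\ell$. Put $f_\pm(\tau)=e^{-\tau/2}h(\pm e^\tau)$ on $[\tau_*,1]$, and $f_\pm=0$ elsewhere. Write $p=f^+$ and $q=f^-$. During a step, $q\le\kappa b$. Norms without a subscript ± include both sides. Let $I_j=[j-2,j+2]$.

Let $\mathsf S$ and $\mathsf T$ denote convolution with
$$\mathsf S(\tau)=\frac1{2\pi\cosh(\tau/2)},\qquad\mathsf T(\tau)=-\frac1{2\pi\sinh(\tau/2)} .$$
We have $\int\mathsf S=1$, $-\int\tau\mathsf T=\pi$, $|\mathsf S'|\le\mathsf S/2$ and $\mathsf T'\ge|\mathsf T|/2$. Put $\|g\|_{\mathsf D}^2=\frac12\iint\mathsf T'(\tau-\tilde\tau)(g-\tilde g)^2$, where a tilde denotes evaluation at $\tilde\tau$.

A change of variables in the Hilbert transform gives, for $\tau_*+1\le\tau\le\log2$,
$$e^{\tau/2}\partial_tf_\pm+W_\pm(f_\pm'+\tfrac12f_\pm)=-\dot{\mathfrak g}+\text{l.o.t.},\qquad W_\pm=\mathsf Sf_\mp+\mathsf Tf_\pm.\tag{8}$$
The lower order terms (l.o.t.) are:

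- a smooth addition to $W_\pm$, of size $(A+\kappa B)e^{-\tau/2}+ve^{\tau/2}$;
- the viscous term $-\nu\Lambda^\sigma(h1_{|s|\le e})$;
- a force of size $ve^\tau$.

The evolution of $h^+$ contains three nonnegative *losses*:

- **(L1)** the lowering of the level by $\mathfrak g$;
- **(L2)** the convexity defect $\nu(1_{h>0}\Lambda^\sigma h-\Lambda^\sigma h^+)$, with $h$ cut off at $|s|=e$;
- **(L3)** the interaction $p_\pm(\tau)\int_{|\tau-\tilde\tau|<1}\tilde q_\pm|\tau-\tilde\tau|^{-2}d\tilde\tau$.

For $\tau_*+5\le j\le-3$ define
$$\mathcal F_j=[p]^2_{H^{1/2}(I_j)}+\|p_+\|_{L^1(I_j)}\|p_-\|_{L^1(I_j)} .$$
For these $j$, let $z_j$ be the total loss on $I_j$, *retained only while* $\|q\|_{L^1(I_j)}>c_1\|p\|_{L^1(I_j)}$. Here $c_1$ is a small absolute constant. For other $j$ set $\mathcal F_j=z_j=0$.

**Lemma 7.** *During a step,*
$$\dot{\mathcal J}+c\Big(\sum_jk(j)(\mathcal F_j+z_j)+\mathcal D+\frac{B^2}\ell\Big)\le\mathcal B+C\kappa^{-1}\dot{\mathfrak g}+Cw^\gamma(\kappa^{-2}+v^2),$$
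*where $\mathcal B=\sum_\pm\int k\,q_\pm(\mathsf S'+\frac12\mathsf S)p_\mp\,d\tau$. The same holds with $\mathcal J$ replaced by $\mathcal J\pm\varepsilon_1B/2$.*

*Proof.* Split the weight in $\mathcal J$ into two smooth squares, supported in $|s|\le e^2\ell$ and in $|s|\ge e\ell$. By (2), the inner part contributes at most $C(A+\kappa B)^2/\ell+Cv\mathcal J$ through the transport term. Write the outer part as $\sum_\pm\int\mathsf k\,e^{\tau/2}p_\pm\,d\tau$.

Integration by parts shows that the velocity generated by $p$ contributes minus
$$\begin{aligned}&\sum_\pm\Big\{\|\sqrt{\mathsf k}p_\pm\|_{\mathsf D}^2+\iint\Big[\tfrac14(\mathsf k-\tilde{\mathsf k})\mathsf T-\tfrac12(\mathsf k'-\tilde{\mathsf k}')\mathsf T-\tfrac12\big(\sqrt{\mathsf k}-\sqrt{\tilde{\mathsf k}}\big)^2\mathsf T'\Big]p_\pm\tilde p_\pm\Big\}\\&\quad+\iint\Big[\tfrac12(\mathsf k+\tilde{\mathsf k})\mathsf S-(\mathsf k-\tilde{\mathsf k})\mathsf S'-(\mathsf k'+\tilde{\mathsf k}')\mathsf S\Big]p_+\tilde p_- .\end{aligned}$$
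On $[\tau_*,1]$, the difference $\mathsf k-k$ and its derivatives are $O(e^{-3(\tau-\tau_*)/4}+w^\gamma1_{\tau>0})$. So replacing $\mathsf k$ by $k$ in the brackets costs at most $CAB/\ell+Cw^\gamma b(0)$.

For $k$, the last bracket is at least $\min(k,\tilde k)\mathsf S$. The kernel $(k-\tilde k)\mathsf T$ is nonnegative and controls $\sum_j|k'(j)|\,\|p\|_{L^1(I_j)}^2$. That sum controls $\mathcal D$ up to $C(A^2/\ell+\kappa^{-2}w^\gamma)$. The other two kernels cost $C\gamma\mathcal D$, since $|k''|+k'^2/k\le2\gamma|k'|$. We thus gain $\sum k\mathcal F_j+\mathcal D$.

The velocity generated by $q$ on the opposite side gives $\mathcal B$. On the same side it gives the kernel $-\mathsf k\mathsf T'+(\mathsf k/2-\mathsf k')\mathsf T$. This is at most $-c\mathsf k|\tau-\tilde\tau|^{-2}1_{|\tau-\tilde\tau|<1}+C(|\mathsf k'|+\mathsf k'^2/\mathsf k)\mathsf S$, which yields (L3). The errors in these two terms are $O(\kappa\mathcal D+\kappa B^2/\ell+w^\gamma b(0))$.

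By convexity, viscosity costs at most $C\nu\ell^{-\sigma}B\le C\kappa^{-1}\dot{\mathfrak g}$. The other l.o.t. cost $C(A+\kappa B)B/\ell+Cv(\mathcal J+w^\gamma)$. The terms $v\mathcal J$ and $w^\gamma b(0)$ are absorbed using (5) and Young's inequality.

Finally, since $A\ll B$, Poincaré's inequality along consecutive intervals gives $B^2/\ell\le C\sum k\mathcal F_j+C\kappa^{-2}w^{1/2}$. This absorbs the inner errors, which are $O(\varepsilon_1^{1/6}B^2/\ell)$ by Lemma 4. ∎

**Restarts.** At a restart we move the centre, raise the level, and optimize the scale. Only the first operation can decrease $\mathcal J$.

In case (c) it costs at most $CB(d)$, hence at most $C/\kappa$ times the gain. In the other cases it costs at most $C\varepsilon\varepsilon_1^{1/6}B_0$. This is paid as follows.

- In case (a), choose the sign in $\mathcal J\pm\varepsilon_1B/2$ so as to gain $\varepsilon_1B_0/4$.
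- In case (b), use $\varepsilon B_0\le C\int(B^2/\ell+wv^2)dt$.
- In case (d), use the increase $\sqrt\varepsilon B_0$.

In every case we can keep a fixed multiple of $B_0+B(d)$ on the left side.

Call $\bar d=\max(d,\ell_{\rm new})$ the *size* of the restart. We can also keep a fixed multiple of $\int_{|s|<e^{22}\bar d}\zeta_0^2kh^+ds/|s|$, for both the old and the new state. For $|s|\lesssim d$, the old integral is $O(B(d))$, and the new one is gained, up to $CB(d)$, by comparing the optimal scale with a scale tending to zero. For the remaining $s$, optimality bounds both by a multiple of the new $B_0$.

**The controlled measures.** For $i\le0$, let $\mu_i$ be the measure in time that is the sum of:

- $(\mathcal F_i+|k'(i)|k(i)^{-1}b(i)^2)dt+z_i$;
- $(\kappa^{-2}+v^2)dt$, if $i=0$;
- $(B^2/\ell+\nu\ell^{-\sigma}B)dt$ and an atom $B_0$ at each end of the step, if $i=\lfloor\tau_*\rfloor$;
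- at each restart, an atom $B(d)$ if $i=\lfloor\log d\rfloor$, and atoms $e^{i/2}\|p\|_{L^1(I_i)}$ for both states if $i\le\min(-3,\log\bar d+20)$.

Put
$$\mathcal G_j=\sum_ie^{-\vartheta|i-j|}\mu_i,\qquad\mathbf G=\sum_{j\le0}k(j)\,\mathcal G_j([t,t_1]).$$
We also write $\mathcal G_j$ for the density of this measure. Since $\gamma\ll\vartheta$, we have proved
$$\mathcal J(t_1)+c\mathbf G\le C\big(\mathcal J(t)+\kappa^{-1}\mathfrak g([t,t_1])+\kappa^{-2}w^\gamma\big)+\int_t^{t_1}\mathcal B .\tag{9}$$
Where $\ell,\bar d\ll|s|\le1$ and no loss was retained, (L1) and (L2) are still available on the left with weight $k$. It remains to absorb $\mathcal B$.

## 6. Good boxes

Poincaré's inequality along consecutive intervals shows the following. At each time and for each $j$, one side, say −, satisfies
$$\|p_--b(j)\|_{H^{1/2}(I_i)}^2+\|p_+\|_{H^{1/2}(I_i)}^2+b(j)\|p_+\|_{L^1(I_i)}\le Ce^{2\vartheta|i-j|}\mathcal G_j.\tag{10}$$
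Outside the range where $\mathcal F_i$ is defined, this holds with $L^1$ in place of $H^{1/2}$. In particular, $b(j)^2\le Ce^{2\vartheta|j-\tau_*|}\mathcal G_j$.

Given $(j,t_*)$, put $b=b(j,t_*)$ and $T=e^{j/2}/b$. Call $(j,t_*)$ *good* if
$$\mathcal G_j(t_*)\le\eta b^2,\qquad\mathcal G_j([t_*-100T,t_*+100T])\le\eta b^2T,\tag{11}$$
and this window lies in $[t,t_1]$. The first condition forces $\ell\ll e^j\le w$.

We *normalize* a good point by rescaling to $j=t_*=0$ and $b=T=1$, and reflecting so that (10) holds as written at $t=0$. We call + the flat side and − the steep side. We write $\mathcal G=\mathcal G_0$, $b=b(0,t)$ and $\bar G=\mathcal G([-50,50])$.

**Lemma 8.** *At a normalized good point the following hold.*

*(i) For $|t|\le90$, the scale $\ell$ and all restart sizes are $o(1)$. Moreover $c\le b\le C(1+\mathcal G^{1/2})$ and $\kappa^{-600}\nu\le\bar G^{10}$. Tested against smooth functions, the l.o.t. and the jumps of $Z$ contribute $o(\mathcal G)$.*

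*(ii) On $|t|\le40$, $|\tau|\le N$, smooth averages of $f_--1$ are $o(1)$, and*
$$\sup_t\|f_+\|_1+\int[f_+]_{H^{1/2}}^2dt\le C_N(\kappa+\bar G),\qquad\sup_t\|q_-\|_1+\int[f_-]_{H^{1/2}}^2dt\le C_N\bar G .$$

*Proof. Lower order terms.* Since $B(d)\ge d^{3/4}b$ for $d\le1$,
$$Bb\le\ell^{1/4}B^2/\ell,\qquad\nu b\le\ell^{1/8}\nu\ell^{-\sigma}B,\qquad db\le d^{1/4}B(d).$$
The terms involving $v$ carry the factor $e^{j/2}\le\sqrt w$. So all these terms are $O(\mathcal G)$ when $\ell,d\le e^{-10}$, and $o(\mathcal G)$ when $\ell,d=o(1)$.

At a time when $b\ge c$ and $\mathcal G\le\eta$, (10) gives $\ell^{2\vartheta}\le C\mathcal G$, and hence $\nu\le C\mathcal G^{1/(20\vartheta)}$. Since $\nu$ varies by a factor at most $\kappa^{-1}$, this will give the bound on $\nu$.

*Two local balances.* Let $a_\pm=\int\zeta^2e^{\tau/2}f_\pm$, with $\zeta$ supported in $I_0$ and $\int\zeta^2e^{\tau/2}=1$. Let $\bar p_\pm$ be the means of $p_\pm$ on $I_0$. From (8), (10) and the computation in Lemma 7,
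$$da_\pm+c_\zeta\,d\mathfrak g+\|\zeta(f_\pm-\bar p_\pm)\|_{\mathsf D}^2dt=O\big((\kappa b^2+b\mathcal G^{1/2})dt+d\mathcal G\big).\tag{12}$$
On the smaller side the term $b\mathcal G^{1/2}$ is absent. Likewise $\pi_0=\min_\pm\int\zeta^2e^{\tau/2}p_\pm$ satisfies $d\pi_0\le Cd\mathcal G$ and $\pi_0^2\le C\mathcal G$. Also $b\le C(\max_\pm a_\pm^++\mathcal G^{1/2})$.

Let $\Psi$ be convex, with $\Psi'=-1$ on $(-\infty,0]$, $\Psi=0$ on $[\kappa,\infty)$ and $\Psi''\le C/\kappa$. Differentiate $\int\zeta^2\Psi(h)d\tau$ on one side. The transport term produces the form with kernel $\zeta\tilde\zeta(\Psi(h)-\Psi(\tilde h))(\tilde h-h)/(s-\tilde s)^2$. Together with $\mathcal F_0$ this controls the norm in (12). The viscous term is $O(\nu/\kappa)$ times that norm, plus lower order terms. Hence
$$c\|\zeta(f-\bar p)\|_{\mathsf D}^2dt\le d\!\int\zeta^2\Psi(h)+Cd\mathcal G+C\big[(1+b)\|\Psi(h)\|_1+\nu\kappa^{-1}(1+b^2)\big]dt.\tag{13}$$

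*Forward in time.* Let $t''$ be the first of: the time 100, the endpoint $t_1$, and a restart of size greater than $e^{-20}$. By (12) and Gronwall's inequality, $a_-\le1+o(1)$ and $a_+\le o(1)$ up to $t''$.

Let $t'\le t''$ be the last time at which $\|q\|_1\le c_1\|p\|_1$ on $I_0$. Then (12) on the + side gives $\mathfrak g([0,t'])\le Cc_1$. So (12) and (13) give $a_-(t')\ge1-Cc_1$. After $t'$ all losses are counted in $\mathcal G$, so $\int\zeta^2e^{\tau/2}p_-$ decreases by $o(1)$. Thus $\|p\|_1\ge c$ at $t''$.

The atoms in $\mu_0$ now exclude a large restart, so $t''=100$. Repeat the argument with a terminal time in $[95,100]$ at which $q\le C\kappa$. This gives $a_-=1+o(1)$ and $a_+=o(1)$ on $[0,95]$.

*Backward in time.* Let $t'$ be the last large restart in $[-100,0]$. If there is none, take $t'\le-95$ with $\mathcal G(t')\le\eta$. In both cases $\pi_0(t')=o(1)$, so $\pi_0=o(1)$ on $[t',0]$.

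Move backward from 0, as long as $|a_--1|\le1/2$. Then $a_+\le\pi_0$, so (12) bounds the gain by $o(1)$. Now (12) and (13) give $a_-=1+o(1)$ and $a_+=o(1)$. This continues to $t'$ and again excludes a large restart. The atoms $B_0$ and $B(d)$ then give $\ell,d=o(1)$, which proves (i).

For (ii), use wider cutoffs, and initial and terminal times in $45\le|t|\le50$ at which $\mathcal G\le\bar G$. The inequality for $\pi_0$ bounds $p_+$. Then (12) bounds $f_+$. Finally (13) bounds $q_-$ and $f_-$, since $b\|\Psi(h)\|_1\le C_N\kappa\mathcal G$ on the steep side by (10). The claim about averages follows from these bounds and (8). ∎

For each $j$, choose a maximal family of good times with disjoint intervals $[t_*-T,t_*+T]$. We call these *boxes*. By the proof above, two windows $|t-t_*|\le50T$ that meet have the same flat side and almost the same $T$. So these windows have bounded overlap.

Let $\chi_j(t)$ be the maximum of bumps equal to 1 for $|t-t_*|\le3T$ and supported in $|t-t_*|\le4T$. Then $\chi_j=1$ at every good time.

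**Lemma 9.** $\displaystyle\eta\sum_jk(j)\int b(j)^21_{\chi_j<1}dt\le C\mathbf G+C\eta(\mathcal J(t)+\mathcal J(t_1))$.

*Proof.* Times that violate the first condition in (11) are immediate.

For the second, rescale to $j=0$. Call a dyadic time interval $L$ heavy if $\mathcal G(L)\ge c\eta/|L|$. Each violating time lies within $C|L|$ of a heavy interval with $|L|\asymp1/b$. The parent of a heavy interval is heavy, and the minimal heavy intervals are disjoint. So these times contribute at most
$$C\sum_{\rm heavy}|L|^{-1}\le2C\sum_{\rm minimal}|L|^{-1}\le C\eta^{-1}\mathcal G([t,t_1]).$$

Suppose finally that (11) holds but the window contains an endpoint. At that endpoint $\|p\|_{L^1(I_j)}\ge cb$. For $t_1$ this was shown in Lemma 8. For $t$ it follows from the upper bound on $da_\pm$ in (12). The distance to the endpoint is at most $100e^{j/2}/b$. So these times contribute at most $Ce^{j/2}\|p\|_{L^1(I_j)}$, and the weighted sum of these is at most $C\mathcal J$. ∎

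**Roughness of the flat side.** In a normalized box use the variable $\varrho=\sqrt s$. For a function $\psi$ on a $\varrho$-interval, put
$$\psi^\sharp(\varrho)=\sup_{\varrho'}\big(\psi(\varrho')-\lambda|\varrho-\varrho'|\big)^+,\qquad\|\psi\|_*=\|\psi^\sharp\|_2+\|\psi^-\|_1+\eta\|\psi^-\|_2 .$$
By the maximal theorem, changing $\lambda$ by a fixed factor gives an equivalent quantity. On $[e^{-1},e]$ define
$$E_0=\eta\|h^+\|_2+\inf\big\{[\phi]^2_{H^{7/8}}+\|\psi\|_*:\ \theta=\text{affine}+\phi+\psi\big\},\qquad Q_0=[f_+]^2_{H^{1/2}(I_0)} .$$
Define $E_j,Q_j$ by scaling, with the dimension of $b^2$. The choice $\psi=-h$ gives $E_j\le C(\mathcal G_j+\eta^2)$ in normalized units. Put
$$\mathcal H_j=\mathcal G_j+\sum_ie^{-\vartheta|i-j|}\big[\chi_i(E_i+Q_i)+\eta b(i)^21_{\chi_i<1}\big],$$
$$\mathbf H=\sum_jk(j)\mathcal H_j([t,t_1]),\qquad\mathbf E=\sum_jk(j)\int\chi_j(E_j+Q_j)dt .$$
These are finite by smoothness. Lemma 9 gives
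$$\mathbf H\le C(\mathbf G+\mathbf E)+C\eta(\mathcal J(t)+\mathcal J(t_1)).\tag{14}$$

In a normalized box let $\Delta=\sum_{i,\pm}e^{-|i|/4}\inf_c\|q_\pm-c\|_{L^1(I_i)}$, and
$$\mathcal K=\mathcal G+\Delta^2+\sum_{|i|\le N+10}\big(E_i+[f]^2_{H^{1/2}(I_i)}\big),\qquad K=\mathcal K([-40,40]).$$
We claim that
$$K\le C_N\min\big(\eta,\ \mathcal H_0([-50,50])\big).\tag{15}$$
First, $\Delta^2\le C\min(\kappa^2b^2,\mathcal H_0)$. Next, for each $|i|\le N+10$ there are two cases. Either $\chi_i\ge1/2$ on $[-40,40]$, and then $E_i+Q_i\le C_N\mathcal H_0$. Or $\chi_i<1$ for a definite time, and then $\mathcal H_0([-50,50])\ge c_N\eta$. In both cases Lemma 8(ii) completes the proof.

Consequently, errors of size $o(K)$ in each box sum to $o(\mathbf H)$.

## 7. Coarse fluctuations

Let $\chi(\tau,t)=\sum_j\chi_j(t)\varpi(\tau-j)$, where the $\varpi(\cdot-j)$ form a smooth partition of unity with $\varpi$ supported in $[-1,1]$. We treat the part where the flat side is +; the other part is symmetric.

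Write $X\simeq0$ if $\iint k\chi X=o(\mathbf H)$. Derivatives of $\chi$ are bounded in normalized units and are supported where $\mathcal H\ge c\eta$. So
$$\partial_tX\simeq0\ \text{ and }\ \partial_\tau X\simeq0\qquad\text{if }|X|\le C\eta(\eta+\mathcal K^{1/2}).\tag{16}$$

A *fluctuation* is a sum of terms $\omega*f_\pm'$, where $\omega$ and its derivatives are $O(e^{-|\tau|/2})$. Fluctuations are $O(\mathcal K^{1/2})$, and we denote them by $\phi$. We write $\phi^\flat$ for a fluctuation of $f_+$ alone with compactly supported kernel.

Let $Y=f+2f'$ and $y_\pm=\varphi*Y_\pm$. Then $|y_+|\le C\eta$ and $y_-=1+o(1)$. Each term $\omega*f_\pm'$ equals $(\int\omega)y_\pm'$ plus the derivative of a fluctuation.

The fluxes in (8) are $\Phi_\pm=W_\pm Y_\pm/2$. Locally, $W_\pm-y_\mp$ is $O(\mathcal K^{1/2})$ in $H^{1/2}$, and $Y_\pm-y_\pm$ is $O(\mathcal K^{1/2})$ in $H^{-1/2}$. So for $\omega\in C_c^\infty$,
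$$2\,\omega*\Phi_\pm=y_\mp\,\omega*Y_\pm+y_\pm\,\omega*W_\pm-y_+y_-\!\int\!\omega+O(\mathcal K).\tag{17}$$
Up to l.o.t., $e^{\tau/2}\partial_tY=-2\Phi'$. Hence $\dot y_-=O(\mathcal K^{1/2}+\mathcal K)$ and $\dot y_+=O(|\phi^\flat|+\eta\mathcal K^{1/2}+\mathcal K)$.

**Lemma 10.** *Let $\delta=\inf_c\|f_+-c\|_{L^2(\tau-N,\tau+N)}$. Then $\delta^2\simeq0$. Moreover $y_+\phi\simeq0$ for every fluctuation $\phi$.*

*Proof. Step 1: linear terms.* Let $\mathbf N=(\varphi*(\Phi_--\Phi_+),\ \varphi'*\Phi_+)$. The gain cancels in both components. So (8) gives $\mathbf N=-\partial_t(e^{\tau/2}\mathbf z)+O(\mathcal K)$, where $\mathbf z$ consists of compactly supported averages of $f$. Differentiating this relation in $\tau$ gives $\mathbf N=2\mathbf N'+2\partial_t(e^{\tau/2}\mathbf z')+O(\mathcal K)$. Inserting (17),
$$\begin{pmatrix}-\pi y_+-2y_-&2y_++\pi y_-\\y_-&y_+\end{pmatrix}\begin{pmatrix}y_+'\\y_-'\end{pmatrix}=\partial_t(e^{\tau/2}\phi_0)+y_+\phi_1'+y_-\phi_2'+O(\mathcal K).$$
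Here $\phi_0=o(1)$ uniformly, by Lemma 8. The matrix is invertible near $(0,1)$.

Multiply by its inverse and by $g=y_+^ay_-^{1-a}$, where $a=1$ or $2$. Integrate by parts using (16). For every fluctuation $\phi$ we obtain
$$g\phi\simeq O\big(|y_+|^{a-1}|\phi^\flat|\,\mathcal K^{1/2}\big).\tag{18}$$
In particular, $(y_+^2/y_-)\phi\simeq0$.

*Step 2: a square function identity.* Let $\omega_2$ be the function $e^{-\tau/2}\exp(-e^{-\tau/2})$, smoothly cut off at $|\tau|\asymp R$. Let $\omega_1=e^{-\tau/2}\omega_2$ and $y_i=\omega_i*Y_+$. By (17),
$$e^{\tau/2}\dot y_1=-y_-y_2'-y_+\phi+O(\mathcal K).$$
Differentiate $e^{\tau/2}y_1^2/y_-$ in time, and use (16) and Step 1. The result is $y_1y_2'\simeq0$.

Without the cutoff, $\omega_1=\omega_2+2\omega_2'$. So $y_1=c_Ry_2+2y_2'+O(e^{-cR}\mathcal H^{1/2})$. By (16), $y_2y_2'\simeq0$. Let $\kappa\to0$ and then $R\to\infty$. We get $(y_2')^2\simeq0$ for the uncut kernel. The same argument applies to each translate of that kernel.

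The map $f_+'\mapsto y_2'$ has Fourier multiplier $2\Gamma(2+2i\xi)$. Its reciprocal is entire and grows at most exponentially in horizontal strips. So every Gaussian is a superposition of translates of this kernel, with a weight that decays faster than any exponential. Hence the square of any Gaussian mollification of $f_+'$ is $\simeq0$.

Mollifying at width $\epsilon$ changes $f_+$ by $O((\epsilon\mathcal K)^{1/2})$ in $L^2$. Thus $\delta^2\simeq0$. Now (18) with $a=1$ gives the second claim. ∎

## 8. Fine fluctuations

This is the only part of the proof of Proposition 5 that uses FS(κ/2).

**Lemma 11.** $\mathbf E=o(\mathbf H)$.

Work in a normalized box. Subtract $\int F(0)dt$ from $\theta$ and $m$, and use only the continuous part of $Z$. The resulting errors are $o(K)$ by Lemma 8. Since $y_-$ varies by $O(K^{1/2})$, we may adjust the normalization so that $y_-=1+O(K^{1/2})$.

The main velocity on the flat side is then $\sqrt s$, that is, $\dot\varrho=1/2$. Let $\varrho_0=e^{-N/2}$. Choose $t_i\in[-15,4]$ with $\mathcal K(t_i)\le C_NK$. Consider the *tube*
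$$\varrho\in[\varrho_0/e,\,e\varrho_0]+(t-t_i)/2,\qquad0\le t-t_i\le10 .$$

**Claim.** *In the middle half of the tube, $\theta=\text{affine}+\phi+\psi$, with*
$$[\phi]_{H^{7/8}}^2+\|\psi\|_*+\eta\|h^+\|_2+\int_{t_i+1/2}^{t_i+8}\|\zeta\psi\|_{H^{1/2}}^2dt\le C\varrho_0^{5/4}(E_{-N}+\mathcal G_{-N})(t_i)+e(t).$$
*Here $\zeta$ is a cutoff moving with the tube, $\int e\,dt=o(K)$, and $C$ is independent of $N$.*

*Proof.* We shrink the tube slightly at each step. Under rescaling from scale $-N$, the squared $H^{7/8}$ seminorm gains $\varrho_0^{5/4}$, the $L^2$ norm gains $\varrho_0^{3/2}$, and the $L^1$ norm gains $\varrho_0^2$. So it suffices to propagate the initial quantities with absolute constants.

*Step 1: a comparison function $P$, with $\psi=\theta-P$.* If $K>\kappa^{1/2}$, take $P=m(t)$ and $\phi=0$. Then $\psi^\sharp\le C_N\kappa b$, which is an admissible error, and $\|\psi\|_1\le C_NK$ by Lemma 8.

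Suppose $K\le\kappa^{1/2}$. At each time, patch the decompositions that define the $E_j$. This writes $\theta-m+y_+\varrho$ as a sum of a function that is $O_N(\mathcal K^{1/2})$ in $H^{7/8}$ and one that is $O_N(\mathcal K/\eta)$ in $L^2$. Mollify the first at scale $K^{3/5}$. We obtain $u=U+u_2$ on the tube, with
$$\int\|U-\sqrt s\|_{H^{7/8}}dt\le C_NK^{1/2},\qquad\int\|U-\sqrt s\|_{C^{1.1}}dt\le C_NK^{1/16},\qquad\int\|u_2\|_2dt\le C_NK/\eta .$$

Take a nearly optimal decomposition for $E_{-N}(t_i)$ and mollify its $\phi$ at the same scale. The discarded part has height much less than $\lambda K^{3/5}$, so its $*$-norm is $O_N(K^{1/2+21/40})=o(K)$.

Let $P$ be the transport by $U$ of the affine and mollified parts. The initial slope is $O_N(\kappa^{1/4})$. So $P=\text{affine}+\phi$, with $[\phi]^2\le C[\phi(t_i)]^2+o(K)$. Moreover
$$|P-m(t_i)|\le C_N\kappa^{1/4},\qquad\|P_s\|_{C^{0.1}}\le C_N\kappa^{1/32},\qquad\psi_t+u\psi_s=-P_su_2+\text{viscous terms}.$$
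The source $P_su_2$ is $o(K)$ in $L^1_tL^2$. The viscous terms are negligible below, by convexity and the bound on $\nu$ in Lemma 8.

*Step 2: negative parts in $L^2$.* Let $g=\psi$ or $g=-h$, restricted to the tube. Inside the tube, $u=\sqrt s+Hg+V$ with $\int\|V\|_{\rm Lip}dt=o(1)$. Also
$$\|u-\sqrt s\|_4+\|g^-\|_4\le C_N(\mathcal K+K)^{1/2}.$$
For $g=\psi$ this uses that, by the equation, smooth moving averages of $\psi$ remain $O_N(K^{1/2})$.

Let $\xi^3=\zeta^6/(2\varrho)$. This weight solves the continuity equation for $\sqrt s$. We have
$$\int\xi^3(g^-)^2\Lambda g\le-\int(\xi g^-)^2\Lambda(\xi g^-)+\int(\xi g^-)^2[\Lambda,\xi]g^-\le C_N\|\zeta^3g^-\|_2\|g^-\|_4^2 .$$
The term in which $u-\sqrt s$ meets the derivative of the weight is at most $C_N\|\zeta^3g^-\|_2(\mathcal K+K)$. Gronwall's inequality gives
$$\sup_t\|g^-\|_2\le C\|g^-(t_i)\|_2+C_NK.\tag{19}$$
After multiplication by $\eta$, this is the required bound. Steps 3 and 4 concern only the case $K\le\kappa^{1/2}$.

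*Step 3: a crude upper bound.* We show that $\theta-m(t_i)\le C_N\kappa^{1/4}$ on the tube.

Take a fixed space interval, slightly larger than the range of the tube and contained in $s>0$. Let $\mathrm{dist}$ be the distance to its boundary. Maximize $(\theta-m(t_i))\,\mathrm{dist}^4$ over this interval and over the times of the tube. Suppose the maximum exceeds $\kappa^{1/4}$. At the maximum point let $M_0=\theta-m(t_i)$ and $R=\mathrm{dist}/100$.

We have $b(t_i)\le C$ and $\int b^2\le C$. So within an earlier time span $T=C_N\kappa^2/M_0^2$ there is a time, not before $t_i$, at which $\kappa b\le c_NM_0$. At that time $\theta-m(t_i)\le M_0/2$.

Between these two times, take the frame with radius $R$, level $m(t_i)$ and unit $R/2T$. It is small, and its centre and radius change by $o(R)$. Indeed, all the relevant quantities are $O_N(\kappa/(M_0R^2))=O_N(\kappa^{3/4})$. So FS gives $M_0\le M_0/2+o(\kappa^{1/4})$, a contradiction.

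*Step 4: the upper envelope.* Label the trajectories of $U$ by their initial value of $\varrho$. In this variable the flow is almost an isometry. For a label $a$, let $r=r(a)$ be the least number $r\ge K$ such that
$$\psi\le\lambda\max(r,|a'-a|)$$
on every trajectory $a'$ at every time. By Step 3, $r\le C_N\kappa^{1/4}/\lambda$. Also $\|\psi^\sharp\|_2\le C\|\lambda r\|_2$ at all times.

Let $\mathsf M$ be the maximal operator. Along the trajectory $a$, put
$$\mathcal M(a)=\int\mathsf Mu_2\,dt+\|\mathsf M\psi^-\|_{L^2_t}+\mathsf M\psi^-(t_i).$$
By Step 1 and (19), $\|\mathcal M\|_2\le C_NK/\eta$.

Suppose $r>K$ and $\mathcal M(a)\le\eta^2r$. Then $\psi=\lambda r$ at some point with $|a'-a|\le r$. From that point back to $t_i$, take the frame with radius $c_Nr$, unit $c_N^2r$ and level $P$. It follows the trajectory of $U$ to within $o(r)$, and its radius remains comparable to $r$, with constants depending on $N$. In this frame
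$$\theta\le C_N\lambda\ \text{ on }[-8,8],\qquad n\le C_N\big(\lambda+r^{-1}\mathsf M\psi^-+r^{1/2}(1+\mathcal G^{1/2})\big).$$
So the frame is small, and FS gives
$$\lambda r\le\max_{|a''-a|\le2r}\psi(a'',t_i)+o(\lambda r).$$
It follows that $\lambda r\le C\mathsf M\psi^\sharp(a,t_i)$. In all cases, therefore,
$$\|\lambda r\|_2\le C\|\psi^\sharp(t_i)\|_2+C_N(\lambda+\lambda\eta^{-3})K=C\|\psi^\sharp(t_i)\|_2+o(K).$$

*Step 5: mass balance.* By (2), with $\xi^2=\zeta^2/(2\varrho)$,
$$\frac d{dt}\int\zeta^2\psi\,d\varrho\ge\|\xi\psi\|^2_{\dot H^{1/2}(ds)}-C_N\|\psi\|_1(\|\psi\|_1+\|V\|_{\rm Lip})-e(t).$$
The middle term has integral $o(K)$. If $K>\kappa^{1/2}$, this follows from $\|\psi\|_1\le C_NK$. Otherwise it follows from $\|\psi\|_1\le C_NK/\eta$ and $\int\|V\|_{\rm Lip}\le C_N\kappa^{1/32}$.

The positive part of $\psi$ is already controlled. So this inequality bounds $\|\psi^-\|_1$ at each time. Integrating to a time in $[t_i+8,t_i+10]$ at which $b\le C$ bounds the $H^{1/2}$ integral. This proves the Claim. ∎

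*Proof of Lemma 11.* Divide $[-15,4]$ into intervals of length $\varrho_0/10$. In each, use Chebyshev's inequality to choose $t_i$ so that $\mathcal K(t_i)\le C_NK$ and
$$\varrho_0\sum_i(E_{-N}+\mathcal G_{-N})(t_i)\le C\mathcal H_{-N}([-40,40]).$$
For $|t|\le4$, the middle halves of the tubes cover $[e^{-1},e]$ with bounded overlap.

Make each $\phi_i$ orthogonal to affine functions on its interval. The affine parts then differ from one common affine function by $O_N(\delta+\|\psi_i\|_1)$. Patching with a partition of unity gives
$$\int_{-4}^4\chi_0(E_0+Q_0)dt\le C\varrho_0^{1/4}\mathcal H_{-N}([-40,40])+C_N\int_{-4}^4\chi_0\delta^2dt+o(K).$$
Sum over boxes, using $k(j)\le k(j-N)$, (15) and Lemma 10. We get $\mathbf E\le(Ce^{-N/8}+o(1))\mathbf H$ for every fixed $N$. ∎

## 9. Proof of Proposition 5

We add to $\mathcal J$ the corrector
$$\Pi=\int k\chi\,e^{\tau/2}(q_+-q_-)\,d\tau ,$$
together with its mirror image on boxes of the other orientation. It vanishes at $t$ and at $t_1$.

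With the corrector, $h^+$ is replaced by $(1+\chi)h^+-\chi h$ on the flat side and by $(1-\chi)h^++\chi h$ on the steep side. Both expressions are convex, and their sum is nondecreasing in $m$. So the effects of $\mathfrak g$ and of the viscous defect on $\Pi$ are covered by (L1) and (L2). By Lemma 8(ii), those losses were not retained on the support of $\chi$.

The l.o.t., the jumps of $Z$ and the derivatives of $k\chi$ contribute $o(\mathbf H)$. Hence in (9) we may replace $\int\mathcal B$ by
$$\int\mathcal B\,dt-\iint k\chi\big[W_+(q_+'+\tfrac12q_+)-W_-(q_-'+\tfrac12q_-)\big]+o(\mathbf H).$$

We estimate these terms in turn.

- The part of $\mathcal B$ with weight $1-\chi$ is at most $C\kappa\iint kb^21_{\chi<1}=o(\mathbf H)$.
- By (10), $b\,\mathsf Sq_-\le C\kappa\mathcal G$ and $\|q_-\|_2^2\le C\kappa^2\mathcal G$ in a box. So every term containing $q_-$ is $o(\mathbf H)$, except the principal part of $\iint k\chi(\mathsf Tf_-)q_-'$. That part is nonpositive, as in (2).
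- The term $\iint k\chi(\mathsf Tf_+)q_+'$ is $O(\sqrt{\mathbf H\mathbf E})$. This is $o(\mathbf H)$ by Lemma 11.

In the remaining terms, the two copies of $\frac12q_+\mathsf Sp_-$ cancel exactly. After an integration by parts, what is left is
$$\iint k\chi\,q_+\big(2\mathsf S'f_--\tfrac12\mathsf Tf_+\big)+o(\mathbf H).$$
Locally in $L^2$ we have $q_+=-y_++O(\delta+\|p_+\|_1)$. Moreover $\|p_+\|_1\le C\min(\eta,\mathcal G)$. After mollification, the bracket is a fluctuation. So Lemma 10 shows that this integral is $o(\mathbf H)$.

By (14) and Lemma 11, $\mathbf H\le C\mathbf G+C\eta(\mathcal J(t)+\mathcal J(t_1))$. For $\kappa\le\kappa_0$ we can therefore absorb the error in (9):
$$\mathcal J(t_1)+\mathbf G\le C\big(\mathcal J(t)+\kappa^{-1}\mathfrak g([t,t_1])+\kappa^{-2}w^\gamma\big).$$
Since $\mathbf G\ge c(\int\mathcal D+\sum B_0)$, Proposition 5 follows. This completes the proofs of Theorems 1 and 2. ∎
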